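\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathsf{D}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\title[Waves in randomly perforated domains]{From the strange term to radiative transfer and diffusion: waves in randomly perforated domains}
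\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} We study the Schr\"odinger and wave equations with Dirichlet conditions in $\R^3$ perforated by random balls. The centres form a Poisson process with spacing $\eps$ and the radii are i.i.d.\ of the critical size $\eps^3$. We show that the homogenized operator $-\Delta+C_0$ describes the evolution up to times $\eps^{-3+\delta}$, for every $\delta>0$, and that it fails at times of order $\eps^{-3}$. On this scale the phase-space density of the wave converges in probability to the solution of a linear Boltzmann equation, whose collision rate is given by the second moment of the radii. The error estimate is algebraic and holds up to times $\eps^{-3-1/30}$, at which the motion is diffusive.

\section{Introduction}

This paper is about the propagation of waves through many small random holes in $\R^3$. Given a Poisson point process $\Phi$ of intensity $\lambda>0$ and bounded i.i.d.\ marks $\{\rho_z\}_{z\in\Phi}$, let
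\begin{equation}\label{holes}
H^\eps:=\bigcup_{z\in\Phi}\overline{B_{\eps^3\rho_z}(\eps z)},\qquad D^\eps:=\R^3\setminus H^\eps ,
\end{equation}
and let $L_\eps$ be the operator $-\Delta$ in $D^\eps$ with Dirichlet conditions. The scaling \eqref{holes} is the critical one. As $\eps\downarrow0$, the resolvent of $L_\eps$ converges to that of
\begin{equation}\label{strange}
-\Delta+C_0,\qquad C_0:=4\pi\lambda\,\E_\rho[\rho],
\end{equation}
where the ``strange term'' $C_0$ is the mean density of capacity of the holes \cite{Kac,RT,PV,CM,GHV}. For the Poisson problem in a bounded domain, Giunti \cite{Giunti} bounds the homogenization error by $|\log\eps|\,\eps^{3/5}$. The error is governed by the fluctuations of the density of capacity around $C_0$.

In the Poisson problem these fluctuations remain a small correction. For a wave that travels for a long time, they accumulate. The theory of multiple scattering, which goes back to Foldy \cite{Foldy}, predicts that the homogenized wave is eventually destroyed and that its energy then obeys an equation of radiative transfer. We prove this prediction. Consider a solution of $i\partial_tu_\eps=L_\eps u_\eps$. It goes through three regimes:
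\begin{itemize}
\item For $t\leq\eps^{-3+\delta}$, it is close in $L^2$ to the solution of the homogenized equation.
\item For $t=\eps^{-3}T$ and $x=\eps^{-3}X$, its density in phase space converges in probability to the solution of
\begin{equation}\label{boltz.intro}
\partial_TF+2k\cdot\nabla_XF=2\sigma|k|\,(F^\circ-F),\qquad \sigma:=4\pi\lambda\,\E_\rho[\rho^2],
\end{equation}
where $F^\circ$ is the average of $F$ over the directions of $k$.
\item For $1\ll T\leq\eps^{-1/30}$, it spreads diffusively, with diffusivity $2|k|/(3\sigma)$.
\end{itemize}
The same holds for the wave equation, with $2k$ replaced by the homogenized group velocity. Thus the first moment of the radii gives the strange term, and the second moment gives the mean free path $\eps^{-3}/\sigma$ beyond which the strange term no longer describes the medium.

The convergence of waves to the homogenized evolution on bounded time intervals is classical \cite{RT,CDMZ}. For the stationary problem, general random holes are treated in \cite{GHV,Sato}, and fluctuations of solutions and eigenvalues in \cite{FOT,HJ,BF}. In all these works the scattering by the fluctuations is a vanishing effect.

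Kinetic limits are known for weak or smooth perturbations of the medium. The linear Boltzmann equation was derived for weak random potentials by Spohn \cite{Spohn} for short kinetic times and by Erd\H{o}s and Yau \cite{EY} for all kinetic times. Lukkarinen and Spohn \cite{LS} treat lattice waves; see \cite{RPK} for the formal theory. Eng and Erd\H{o}s \cite{EE} consider a low density of smooth scatterers that are weak enough for the Born series to converge. Diffusion beyond the kinetic time was first proved by Erd\H{o}s, Salmhofer and Yau \cite{ESY}, and later by different methods in \cite{Her,BDH}. None of these results applies to \eqref{holes}. The holes are impenetrable, and each unit cube contains about $\eps^{-3}$ of them, which together shift the energy by an amount of order one. To our knowledge, neither a kinetic nor a diffusive limit was known for waves among random impenetrable obstacles. Our method owes most to the work of Black, Drogin and Hern\'andez \cite{BDH} on the lattice Anderson model; see Subsection \ref{sub.ideas}.

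\subsection*{Organization of the paper}
Section \ref{s.main} contains the setting, the main results and an outline of the argument. Part $(a)$ of Theorem \ref{t.main} is proved in Section \ref{s.a} and part $(b)$ in Section \ref{s.b}. Section \ref{s.aux} collects the facts on Poisson processes and Wiener sausages that we need.

\section{Setting and main results}\label{s.main}

We assume that
\begin{itemize}
\item[(i)] $\Phi$ is a Poisson point process in $\R^3$ of intensity $\lambda>0$;
\item[(ii)] the marks are i.i.d., independent of $\Phi$, and take values in $(0,1]$.
\end{itemize}
Any bounded law of positive marks reduces to (ii) after rescaling $\eps$ and $\lambda$. The holes may overlap. Functions on $D^\eps$ are extended by zero, and functions of $L_\eps$ act as zero on $L^2(H^\eps)$.

Let either $h(s)=s$ or $h(s)=\sqrt s$. For a deterministic $f\in L^2(\R^3)$ we set
\[
u_\eps(t):=e^{-ith(L_\eps)}f,\qquad u(t):=e^{-ith(-\Delta+C_0)}f .
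\]
The first choice of $h$ is the Schr\"odinger equation. The second is the wave equation $\partial_t^2w+L_\eps w=0$, written for $u_\eps=\sqrt{L_\eps}\,w+i\partial_tw$.

\subsection*{Notation}
We write $\E$ for the expectation over the holes and $\E_\rho$ for that over a single mark. The symbol $\|\cdot\|$ is the $L^2$-norm or the operator norm, and $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. Scalar products are antilinear in the first entry. The Fourier transform is unitary, $b(\D)$ is the Fourier multiplier with symbol $b$, and $b^\circ(k)$ is the average of $b$ over the sphere of radius $|k|$. We fix an annulus $\cA_0=\{k_0\leq|k|\leq k_1\}$ with $k_0>0$. Constants, including those in $\lesssim$, may depend on $\lambda$, on the law of $\rho$ and on $\cA_0$. We abbreviate
\[
a:=\eps^3,\qquad R:=|\log a|,\qquad\Lambda:=a^{-1/90}=\eps^{-1/30}.
\]
For $x\in\Z^3$, let $\chi_x$ be the indicator function of $Q_x:=x+[0,1)^3$ and let $\Pi_x:=\sum_{|y-x|\leq R+5}\chi_y$. We denote by $\|\cdot\|_{r\to s}$ the operator norm from $\ell^r(\Z^3;L^2(Q_0))$ to $\ell^s(\Z^3;L^2(Q_0))$.

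As is customary for random matrices, we write $X\prec Y$ or $X=O_\prec(Y)$ if, for all $\delta,N>0$,
\[
\P\bigl(|X|>a^{-\delta}Y+a^N\bigr)\leq a^N\qquad\text{for }a\leq a_0(\delta,N),
\]
uniformly in all parameters such as lattice points and energies. Powers of $R$ are $\prec1$. All variables to which we apply this notation are surely bounded by a fixed power of $a^{-1}$. Hence $\prec$ is preserved by products, by expectations, and by sums and maxima of polynomially many terms. For deterministic $Y$ it is equivalent to the corresponding bounds on all moments. Minkowski's inequality also gives the following \emph{summation rule}. If $X_x\prec\Psi$, and $0\leq Y_x\leq\bar Y_x$ with deterministic $\bar Y_x$ such that $\sum_x\bar Y_x\leq a^{-C}$, then
\begin{equation}\label{sum.rule}
\sum_x|X_x|Y_x\prec\Psi\sum_xY_x .
\end{equation}

\subsection{Main result}
We measure the distribution of a wave $w$ in macroscopic position $ax$ and momentum $k$ by
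\[
W(w;\xi,b):=\langle w,A[b]w\rangle,\qquad A[b]:=e^{ia\xi\cdot x}\,b(\D),\qquad \xi\in\R^3 .
\]
Up to an error $a|\xi|\,\|\nabla b\|_\infty\|w\|^2$, this is the Wigner transform of $w$ tested against $e^{i\xi\cdot X}b(k)$.

Let $v(k):=\nabla_k\,h(|k|^2+C_0)$. Consider the random flight $(X_T,K_T)$ with $X_T=\int_0^Tv(K_s)\,ds$, where $K_T$ jumps at rate $\sigma|v(K_T)|$ to a uniformly distributed point of the sphere of radius $|K_T|$. Its law solves
\begin{equation}\label{boltz}
\partial_TF+v(k)\cdot\nabla_XF=\sigma|v(k)|\,(F^\circ-F),
\end{equation}
which is \eqref{boltz.intro} when $h(s)=s$. The dual evolution is
\begin{equation}\label{dual}
e^{T\cL_\xi}b(k)=\mathbf E\bigl[e^{i\xi\cdot X_T}b(K_T)\,\big|\,K_0=k\bigr],\qquad \cL_\xi b:=i\xi\cdot v\,b+\sigma|v|\,(b^\circ-b).
\end{equation}

\begin{thm}\label{t.main}
Assume {\rm(i)--(ii)}. Let $\eps\in(0,1]$, and let $\|f\|=1$ and $\supp\hat f\subseteq\cA_0$. The function $f$ may depend on $\eps$. Then:
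\begin{itemize}
\item[(a)] For every $\delta>0$ and $t\geq0$,
\[
\E\bigl[\|u_\eps(t)-u(t)\|^2\bigr]\leq C_\delta\bigl(\eps^{3-\delta}\,t+\eps^{1/3}\bigr).
\]
\item[(b)] For every $b\in C^5(\R^3)$ supported in $\cA_0$, every $0\leq T\leq\eps^{-1/30}$ and every $|\xi|\leq\eps^{-1/30}$,
\[
\E\Bigl[\bigl|W\bigl(u_\eps(\eps^{-3}T);\xi,b\bigr)-W\bigl(f;\xi,e^{T\cL_\xi}b\bigr)\bigr|^2\Bigr]^{\frac12}\leq C\eps^{1/10}\|b\|_{C^5}.
\]
\end{itemize}
\end{thm}

\begin{cor}\label{c.main}
Fix any $f\in L^2(\R^3)$ with $\|f\|=1$, and let $K_0$ have law $|\hat f|^2dk$. Let $\pi_\eps^T$ be the image of the random measure $|u_\eps(\eps^{-3}T,x)|^2dx$ under $x\mapsto\eps^3x$. The following limits hold in probability as $\eps\downarrow0$.
\begin{itemize}
\item[(a)] For fixed $T\geq0$, $\xi\in\R^3$ and $b\in C_c^\infty(\R^3\setminus\{0\})$,
\[
W(u_\eps(\eps^{-3}T);\xi,b)\to\mathbf E\bigl[e^{i\xi\cdot X_T}b(K_T)\bigr],
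\]
and $\pi_\eps^T$ converges weakly to the law of $X_T$.
\item[(b)] If $T_\eps\to\infty$ and $T_\eps\leq\eps^{-1/30}$, then the image of $\pi_\eps^{T_\eps}$ under $X\mapsto X/\sqrt{T_\eps}$ converges weakly to the law of $\sqrt{2\mathcal D(K_0)}\,\mathcal Z$. Here $\mathcal D(k):=|v(k)|/(3\sigma)$ and $\mathcal Z$ is an independent standard Gaussian vector.
\end{itemize}
\end{cor}

\begin{rem}
The time scale in Theorem \ref{t.main}, $(a)$ is optimal up to $\eps^{-\delta}$. At time $\eps^{-3}T$, the rescaled density of the homogenized solution converges to the law of $Tv(K_0)$. On the other hand $|X_T|\leq T|v(K_0)|$, with strict inequality with positive probability. By Corollary \ref{c.main}, $\E[\|u_\eps-u\|^2]$ at time $\eps^{-3}T$ therefore stays bounded away from zero, for every fixed $f$ and $T>0$.

The exponents $\frac13,\frac1{10},\frac1{30}$ are not optimized. We do not treat unbounded marks, dimensions $d\geq4$, or holes whose size is comparable to the wavelength.
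\end{rem}

\subsection{Ideas of the proofs}\label{sub.ideas}
An expansion around $-\Delta+C_0$ would have to resolve the energy with precision $o(a)$, in the presence of close and overlapping holes. We avoid this by working with a bounded function of the operator, $P\approx-e^{-L_\eps}$, and by expanding around its \emph{exact} mean. The mean $\E[P]$ is a real radial Fourier multiplier, so it absorbs the strange term and causes no scattering. The fluctuation $P-\E[P]$ has local size $a^{1/2}$. By integration by parts on the Poisson space, its effect is expressed through the change of $P$ when one hole is added. We need this change only to leading order, and it is given by a Wiener sausage.

The main estimate says that the local blocks of $G=(P-\zeta)^{-1}$ are almost deterministic, even when $\Im\zeta$ is smaller than the collision rate $a$. Here we use the scheme of \cite{BDH}: the fluctuations of $G$ are bounded by $\ell^4$-norms of its rows, the mean solves a self-consistent equation, and $\ell^r\to\ell^s$ bounds carry the estimates below the kinetic scale. In \cite{BDH} these bounds come from the non-commutative Khintchine inequality for a potential that is linear in Gaussian variables. Our operator is a nonlinear function of the point process. We obtain the bounds instead from a bootstrap in $\Im\zeta$, in which isotropy supplies the spatial decay of $\E[G]$.

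Once the blocks of $G$ are known, one more integration by parts turns the commutator $i[P,A[b]]$ into $A[\cL_\xi b]$, up to a change of time. We prove this for two independent spectral parameters, which gives results at fixed times and not only for time averages.

\section{Proof of Theorem \ref{t.main}, $(a)$}\label{s.a}

Both parts of the theorem are trivial for $\eps$ bounded away from zero, so we assume that $a$ is small. From now on $z=(y,\rho)$ denotes the centre $y$ and the mark of a hole $B_z:=\overline{B_{a\rho}(y)}$, and $z\in Q_x$ means $y\in Q_x$. The holes form a Poisson process with intensity $\mu(dz)=\lambda a^{-1}dy\,\P(d\rho)$. We write $\partial_zF$ for the change of a functional $F$ when $B_z$ is added. The averaging operator $\mathcal T$ is defined in Section \ref{s.aux}.

\subsection{Reduction to a bounded operator of finite range}
Let $\mathbb W_{x,y}$ be the Wiener measure, for the generator $\Delta$, on paths $X:[0,1]\to\R^3$ from $x$ to $y$. Its total mass is $(4\pi)^{-3/2}e^{-|x-y|^2/4}$. Let $P$ be the self-adjoint operator on $L^2(\R^3)$ with kernel
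\[
P(x,y):=-\mathbb W_{x,y}\bigl(X\cap H^\eps=\emptyset,\ \diam X\leq R\bigr).
\]
By the Feynman--Kac formula and Schur's test, for every realization and every $N$,
\begin{equation}\label{P.basic}
\|P+e^{-L_\eps}\|\leq C_Na^N,\qquad\|P\|\leq1,\qquad\|\chi_xP\|_{\HS}\lesssim1,\qquad\chi_xP=\chi_xP\Pi_x .
\end{equation}
The law of $P$ is invariant under translations and rotations. Hence $\E[P]=p(\D)$ with $p$ real and radial, and $\|p\|_{L^2}\lesssim1$. We set
\[
V:=P-p(\D),\qquad P_z:=\partial_zP,\qquad\tilde P_z:=\mathcal TP_z,\qquad\theta_z:=a^{-1}\E[P_z].
\]
With $e_k(x):=e^{ik\cdot x}$ and $\theta_\rho:=\theta_{(0,\rho)}$, we also set
\[
\Theta_\rho(k,k'):=\langle e_k,\theta_\rho e_{k'}\rangle,\qquad p_0(k):=-e^{-C_0-|k|^2}.
\]

\begin{lem}\label{l.P}
For $z\in Q_x$, the operators $P_z$, $\tilde P_z$ and $a\theta_z$ are self-adjoint, are unchanged by multiplication with $\Pi_x$ on either side, and surely have Hilbert--Schmidt norm $\lesssim aR^2$. Moreover,
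\begin{gather}
\|\chi_xV\|_{\HS}+\int_{Q_x}\bigl(\|P_z-a\theta_z\|_{\HS}+\|\tilde P_z-a\theta_z\|_{\HS}\bigr)\mu(dz)\prec a^{1/2},\label{P.fluct}\\
\|p-p_0\|_{C^2(\R^3)}\prec a,\qquad\bigl|\Theta_\rho(k,k')-4\pi\rho\,|p_0(k)|\bigr|\prec a^{1/2}\quad\text{for }|k|=|k'|\lesssim1.\label{P.mean}
\end{gather}
\end{lem}

\begin{proof}
The kernel $P_z(x_1,x_2)$ is the measure of the paths of diameter at most $R$ that avoid $H^\eps$ and hit $B_z$. This gives the statement on supports. A Brownian motion started at $x_1$ hits $B_z$ with probability at most $a/|x_1-y|$. A path hits $B_z$ during $[0,\frac12]$ or during $[\frac12,1]$, and the heat kernel at time $\frac12$ is bounded. By time reversal,
\[
0\leq P_z(x_1,x_2)\lesssim a\bigl(|x_1-y|^{-1}+|x_2-y|^{-1}\bigr).
\]
So $\|P_z\|_{\HS}\lesssim aR^2$, and the same holds for the averages $\tilde P_z$ and $a\theta_z$. Lemma \ref{l.poisson} applied to $\chi_xP$ bounds the first term of \eqref{P.fluct}.

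Next, $|\partial_{z'}P_z|$ is at most the measure of the paths that hit both balls. The two visits both lie in $[0,\frac23]$, or both lie in $[\frac13,1]$, or one lies in $[0,\frac13]$ and the other in $[\frac23,1]$. From a point of $B_z$, the ball $B_{z'}$ is hit with probability at most $2a/|y-y'|$. With $n(x):=|x-y|^{-1}+|x-y'|^{-1}$, the strong Markov property therefore gives
\[
|\partial_{z'}P_z(x_1,x_2)|\lesssim a^2\Bigl(n(x_1)n(x_2)+\frac{n(x_1)+n(x_2)}{|y-y'|}\Bigr).
\]
This kernel vanishes unless $x_1,x_2,y'$ are all within distance $R+2$ of $y$. Consider $F:=(a^{-1}P_z)_{z\in Q_x}$ as an element of the Hilbert space $L^2(a\mu|_{Q_x};\HS)$. Since $|\cdot|^{-1}\in L^2_{\rm loc}(\R^3)$, we have $\|\partial_{z'}F\|\lesssim aR^C$. Lemma \ref{l.poisson} gives $\|F-\E[F]\|\prec a^{1/2}$. As $a\mu(Q_x)=\lambda$, Cauchy--Schwarz bounds the second term of \eqref{P.fluct}. The third follows, because $\mathcal T$ fixes constants and contracts all moments.

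Finally, let $X$ be a Brownian motion started at $0$, with expectation $\mathbf E$. Let $S_\rho$ be the closed $a\rho$-neighbourhood of $X[0,1]$. The path avoids $H^\eps$ with probability $\exp(-\lambda a^{-1}\E_\rho|S_\rho|)$. Let $\mathcal W$ be this number multiplied by $\1_{\{\diam X\leq R\}}$. Then
\[
p(k)=-\mathbf E\bigl[\mathcal We^{ik\cdot X_1}\bigr],\qquad
\Theta_\rho(k,k')=\mathbf E\Bigl[\mathcal We^{ik'\cdot X_1}\,a^{-1}\!\int_{S_\rho}e^{i(k-k')\cdot x}dx\Bigr].
\]
By Lemma \ref{l.sausage}, $\mathbf E|\mathcal W-e^{-C_0}|\prec a$. This gives the bound on $p$; derivatives only add powers of $|X_1|$. The same lemma gives
\[
\Theta_\rho(k,k')=4\pi\rho\,e^{-C_0}\int_0^1e^{-s|k|^2-(1-s)|k'|^2}ds+O_\prec(a^{1/2})
\]
for bounded $k,k'$, and \eqref{P.mean} follows.
\end{proof}

Fix a compact interval $J\subset(-e^{-C_0},0)$ whose interior contains $p_0(\cA_0)$. By \eqref{P.mean}, there are a compact annulus $\cA\not\ni0$ and $c_0>0$ such that the radial derivative of $p$ satisfies
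\begin{equation}\label{shell}
p'\geq c_0\ \text{ on }\cA,\qquad\text{while}\qquad\operatorname{dist}(p(k),J)\geq2c_0\ \text{ for }k\notin\cA .
\end{equation}

\subsection{Resolvent estimates above the kinetic scale}
For $\zeta=E+i\eta$ with $E\in J$ and $a/\Lambda\leq\eta\leq1$, let
\[
G:=(P-\zeta)^{-1},\qquad\Gamma:=G+\zeta^{-1}=\zeta^{-1}PG .
\]
We measure the blocks of these operators by
\[
g_{xy}:=\delta_{xy}+\|\chi_x\Gamma\chi_y\|_{\HS},\qquad\bar g_y:=\|\chi_0\E[\Gamma]\chi_y\|_{\HS}.
\]
Since $P$ has a real symmetric kernel, $g_{xy}=g_{yx}$. By \eqref{P.basic},
\[
\|\chi_xG\chi_y\|\lesssim g_{xy}\lesssim\delta_{xy}+\|\Pi_xG\chi_y\| .
\]
By invariance, $\E[G]=m(\D)$ for a radial function $m$ with $\Im m\geq0$.

If $\varphi$ is bounded and $1$-Lipschitz and $s\in[0,1]$, Schur's test gives $\|e^{s\varphi}Pe^{-s\varphi}-P\|\lesssim s$. The choice $s=c\eta$ yields the Combes--Thomas bound
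\begin{equation}\label{CT}
g_{xy}\lesssim R^C\eta^{-1}e^{-c\eta|x-y|}.
\end{equation}
It provides the deterministic majorants in all our uses of \eqref{sum.rule}. It also shows that the blocks with $|x-y|\geq a^{-3}$ contribute $O(a^N)$ to all sums below.

\begin{lem}\label{l.above}
Fix $\delta_0\in(0,\frac1{90}]$. For $a^{1-\delta_0}\leq\eta\leq1$ we have
\begin{gather*}
\|\chi_xG\chi_y\|+\|\bar g\|_{\ell^3}+\sum_yg_{xy}^4\prec1,\\
\|\chi_x(G-\E[G])\chi_y\|_{\HS}\prec a^{1/2},\qquad\|(p-\zeta)m-1\|_\infty\prec a/\eta .
\end{gather*}
\end{lem}

This follows by iterating the next lemma, which we shall also use for $\eta<a$.

\begin{lem}\label{l.apriori}
Let $a/\Lambda\leq\eta\leq1$ and $1\leq M\leq\Lambda^2$, and assume that
\begin{equation}\label{M}
\|\chi_xG\chi_y\|\prec M\qquad\text{for all }x,y\in\Z^3 .
\end{equation}
\begin{itemize}
\item[(i)] $\|\chi_xG\|^2+\|\chi_xPG\|_{\HS}^2+\sum_yg_{xy}^2\prec M/\eta$.
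\item[(ii)] For $z\in Q_x$ we have $\partial_zG=-GT_zG$ with $T_z=\Pi_xT_z\Pi_x$. Surely $\|T_z\|_{\HS}\lesssim a\Lambda R^4$, and $\sup_{z\in Q_x}\|T_z-P_z\|_{\HS}\prec a^2\Lambda^3$.
\item[(iii)] If $\sum_yg_{xy}^4\prec Z$ with $Z$ deterministic, then $\|\chi_x(G-\E[G])\chi_y\|_{\HS}\prec(aZ)^{1/2}$.
\item[(iv)] We have $(p-\zeta)m=1+\cE$, where
\[
\cE(\D)=\sum_x\E[\Sigma_xG],\qquad\Sigma_x:=\int_{Q_x}\tilde P_zGT_z\,\mu(dz).
\]
Moreover $\|\cE\|_\infty\prec aM/\eta$ and $\|\bar g\|_{\ell^3}\prec1+aM/\eta$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Lemma \ref{l.above}]
Assume first that \eqref{M} holds at $\zeta$ with $M=a^{-\delta_0/2}$, so that $aM/\eta\leq a^{\delta_0/2}$. By (iv), $\|\bar g\|_{\ell^3}\prec1$. Let $\Psi$ be a deterministic bound such that
\[
r_{xy}:=\|\chi_x(G-\E[G])\chi_y\|_{\HS}\prec\Psi ;
\]
initially we may take $\Psi=M$. From $g_{xy}\leq\delta_{xy}+\bar g_{y-x}+r_{xy}$ we get
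\[
g_{xy}^4\leq16(\delta_{xy}+\bar g_{y-x})^4+4r_{xy}^2g_{xy}^2 .
\]
By (i) and \eqref{sum.rule}, $\sum_yg_{xy}^4\prec1+\Psi^2M/\eta$. By (iii), we may therefore replace $\Psi^2$ by $a+a^{\delta_0/2}\Psi^2$. After a number of steps depending only on $\delta_0$, we reach $\Psi=a^{1/2}$. Hence \eqref{M} holds with $M=1$, and all claims follow at $\zeta$.

Now let $\zeta'=E+i\eta'$ with $\eta'\geq\eta$, let $G'$ be the corresponding resolvent, and assume \eqref{M} at $\zeta'$ with $M=1$. The spectral theorem gives $\|G\chi_y\|\leq(\eta'/\eta)\|G'\chi_y\|$. By the resolvent identity and (i),
\begin{equation}\label{step}
\|\chi_xG\chi_y\|\leq\|\chi_xG'\chi_y\|+\eta'\|\chi_xG'\|\,\|G\chi_y\|\prec\eta'/\eta .
\end{equation}
For $\eta=1$, \eqref{M} is trivial with $M=1$. We conclude by lowering $\eta$ in at most $2/\delta_0$ steps, each by a factor of at most $a^{-\delta_0/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.apriori}]
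Part (i) follows from $GG^*=G^*G=\eta^{-1}\Im G$ and $\|\chi_xPG\|_{\HS}\lesssim\|\Pi_xG\|$.

For (ii), let $G^z:=G+\partial_zG$ and $T_z:=P_z-P_zG^zP_z$. The resolvent identity gives $\partial_zG=-GT_zG$ and $T_z=P_z-T_zGP_z$. The definition and $\|G^z\|\leq\Lambda/a$ give the sure bound. The second formula then gives
\[
\|T_z-P_z\|_{\HS}\lesssim a^2\Lambda R^6\,\|\Pi_xG\Pi_x\|\prec a^2\Lambda^3 .
\]
In particular, $\sup_{z\in Q_x}\|T_z\|_{\HS}\prec a$.

For (iii), we apply Lemma \ref{l.poisson} to $F=\chi_x\Gamma\chi_y$. For $z\in Q_w$,
\[
\|\partial_zF\|_{\HS}\leq\|\chi_xG\Pi_w\|\,\|T_z\|_{\HS}\,\|\Pi_wG\chi_y\| .
\]
By (ii), \eqref{sum.rule} and Cauchy--Schwarz, the squares of these bounds have sum over $w$ at most $O_\prec(a^2Z)$.

For (iv), the expectation of $(P-\zeta)G=I$ gives $\cE(\D)=-\E[VG]$. For compactly supported $f_1$, the covariance identity \eqref{cov} yields
\[
\E\langle Vf_1,Gf_2\rangle=-\int\E\langle\tilde P_zf_1,GT_zGf_2\rangle\,\mu(dz),
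\]
which is the formula for $\cE$. If random operators $Y_x=\Pi_xY_x\Pi_x$ satisfy $\|Y_x\|\prec\Psi$, then
\begin{equation}\label{local.sum}
\sum_x\E|\langle f_1,Y_xGf_2\rangle|\leq\Bigl(\sum_x\E\|Y_x\|^2\,\|\Pi_xf_1\|^2\Bigr)^{\frac12}\Bigl(\E\sum_x\|\Pi_xGf_2\|^2\Bigr)^{\frac12}\prec\frac\Psi\eta
\end{equation}
for unit vectors $f_1,f_2$. Since $\|\Sigma_x\|\prec aM$, we obtain $\|\cE\|_\infty\prec aM/\eta$. By \eqref{P.fluct} and (i), we also have
\[
\|\cE\|_{L^2}\lesssim\|\chi_0\cE(\D)\|_{\HS}\leq\E\bigl[\|\chi_0V\|_{\HS}\|\Pi_0G\|\bigr]\prec(aM/\eta)^{1/2}.
\]
The symbol of $\E[\Gamma]$ is $\gamma=(p/\zeta+\cE)/(p-\zeta)$. By \eqref{shell}, both $\|\gamma\|_{L^2(\cA^c)}$ and $\|\gamma\|_{L^1(\cA)}$ are $\prec1+aM/\eta$. The first norm controls the $\ell^2$-norm of the blocks of $(\gamma\1_{\cA^c})(\D)$. As $\gamma$ is radial, the kernel of $(\gamma\1_\cA)(\D)$ is
\[
\frac1{(2\pi)^3}\int_\cA\gamma(k)\,\frac{\sin(|k||x|)}{|k||x|}\,dk=O\Bigl(\frac{\|\gamma\|_{L^1(\cA)}}{1+|x|}\Bigr).
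\]
The $\ell^3$-norm of $(1+|x|)^{-1}$ over $|x|\leq a^{-3}$ is $\prec1$. Together with \eqref{CT}, this proves the bound on $\bar g$.
\end{proof}

\subsection{From the resolvent to the evolution (Proof of Theorem \ref{t.main}, $(a)$)}
The function $\tau(\zeta):=h(-\log(-\zeta))$ is analytic near $(-e^{-C_0},0)$, and $\tau'>0$ on this interval. It satisfies $\tau(p_0(k))=h(|k|^2+C_0)$. Fix $\phi\in C_c^\infty$, supported in the interior of $J$ and equal to $1$ near $p_0(\cA_0)$. Let $t_0:=a^{-1/8}$ and
\begin{equation}\label{U}
U(t):=F_t(P)f,\qquad F_t(s):=\frac1{2\pi i}\int\frac{\phi(E)\,e^{-it\tau(E+i\eta)}}{s-E-i\eta}\,dE .
\end{equation}

\begin{lem}\label{l.time}
For $0\leq t\leq t_0$ we have $\E[\|u_\eps(t)-u(t)\|^2]^{1/2}\prec a^{1/4}$. For $t_0\leq t\leq1/\eta\leq\Lambda/a$ we have
\[
\sup_{s\in\R}\bigl|F_t(s)-\phi(s)e^{-it\tau(s)}\bigr|+\E\bigl[\|u_\eps(t)-U(t)\|^2\bigr]^{\frac12}\prec a^{1/8}.
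\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{t.main}, $(a)$]
Let $\delta_0:=\min\{\delta/3,1/90\}$. The claim is trivial for $t\geq a^{-1+\delta_0}$, and it follows from Lemma \ref{l.time} for $t\leq t_0$. In the remaining range we choose $\eta=1/t$. By Lemma \ref{l.above},
\[
\Bigl|m-\frac1{p-\zeta}\Bigr|\prec\frac{at}{|p-\zeta|}.
\]
Integration over $E$ gives $\|\E[U(t)]-F_t(p(\D))f\|\prec at$. By Lemma \ref{l.time} and \eqref{P.mean}, it follows that $\|\E[u_\eps(t)]-u(t)\|\prec at+a^{1/8}$. Since $\|u_\eps(t)\|\leq\|u(t)\|=1$, we conclude by
\[
\E\bigl[\|u_\eps(t)-u(t)\|^2\bigr]\leq2-2\Re\langle u(t),\E[u_\eps(t)]\rangle\leq2\,\|\E[u_\eps(t)]-u(t)\|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.time}]
By \eqref{P.fluct}, $\E\|Vw\|^2\prec a$ for every deterministic unit vector $w$. For $F\in C_c^\infty(\R)$, we write $F$ as a Fourier integral and apply Duhamel's formula to $e^{isP}$. As $\int|s\hat F(s)|\,ds\lesssim\|F\|_{H^2}$, this gives
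\[
\E\bigl[\|F(P)f-F(p(\D))f\|^2\bigr]^{\frac12}\prec a^{1/2}\|F\|_{H^2},\qquad\|F(P)-F(-e^{-L_\eps})\|\leq C_Na^N\|F\|_{H^2}.
\]
We first take $F=\phi$, for which $\phi(p(\D))f=f$, and then $F=\phi e^{-it\tau}$, for which $\|F\|_{H^2}\lesssim(1+t)^2$. We obtain
\[
\E\bigl[\|u_\eps(t)-(\phi e^{-it\tau})(P)f\|^2\bigr]^{\frac12}\prec a^{1/2}\qquad\text{for }t\leq\Lambda/a .
\]
For $t\leq t_0$ we may also replace $P$ by $p(\D)$, at the cost $a^{1/2}t_0^2=a^{1/4}$. The first claim then follows from \eqref{P.mean}.

It remains to estimate $F_t$. We apply the Cauchy--Pompeiu formula to $\phi(\Re\zeta)e^{-it\tau(\zeta)}$ on the rectangle $J\times[-c,\eta]$, with $c$ small. There $|e^{-it\tau(E+ir)}|\lesssim e^{-c't|r|}$, because $\tau'>0$ and $t\eta\leq1$. The upper side gives $F_t(s)$, the lower side gives $O(e^{-c''t})$, and the vertical sides give zero. The area integral is at most
\[
C\int_{-c}^\eta(1+|\log|r||)\,e^{-c't|r|}\,dr\lesssim t^{-1}\log t\prec a^{1/8}.\qedhere
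\]
\end{proof}

\section{Proof of Theorem \ref{t.main}, $(b)$}\label{s.b}

In this section we fix
\[
\eta:=a/\Lambda,\qquad\eta':=a\Lambda ,
\]
and we write $G'$ for the resolvent at $E+i\eta'$. Lemma \ref{l.above} applies to $G'$.

\subsection{Resolvent estimates below the kinetic scale}
For a bounded symbol $n$, averaging over the centre of the hole gives
\begin{equation}\label{S}
a^2\!\int\theta_z\,n(\D)\,\theta_z\,\mu(dz)=a\,s[n](\D),
\end{equation}
where
\begin{equation}\label{s.def}
s[n](k):=\lambda\E_\rho\langle\theta_\rho e_k,n(\D)\theta_\rho e_k\rangle=\frac\lambda{(2\pi)^3}\E_\rho\!\int|\Theta_\rho(k',k)|^2n(k')\,dk'.
\end{equation}
By Lemma \ref{l.P}, the functions $\theta_\rho e_k$ and $\nabla_k\theta_\rho e_k$ are supported in $\supp\Pi_0$ and have norm $\prec1$, uniformly in $k$.

\begin{lem}\label{l.below}
Let $E\in J$.
\begin{itemize}
\item[(i)] If $B$ is a union of cubes $Q_x$ and $\diam B\leq10a^{-3}$, then $\|\1_B\Im G'\,\1_B\|_{4/3\to4}\prec a^{-1/4}$.
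\item[(ii)] $\|\chi_xG\chi_y\|\prec\Lambda^2$ and $\|\chi_x(G-\E[G])\chi_y\|\prec\Lambda^4a^{1/4}$.
\item[(iii)] There is a deterministic $\zeta^*$ with $\Im\zeta^*\geq\eta$ and $|\zeta^*-E|\prec a\Lambda^2$ such that, uniformly in $k$,
\[
m(k)=\frac{1+O_\prec(\Lambda^5a^{1/4})}{p(k)-\zeta^*}.
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) By Lemma \ref{l.above} and a union bound, simultaneously for all cubes $Q_x,Q_y\subseteq B$,
\[
\|\chi_x\Im G'\chi_y\|\prec n_{x-y}+a^{1/2},
\]
with a deterministic sequence $n\geq0$ such that $\|n\|_{\ell^3}\prec1$. Let $Y_1$ consist of the blocks of $\1_B\Im G'\1_B$ with $n_{x-y}>a^{1/2}$, and let $Y_2$ consist of the others. The sequence $n\1_{\{n>a^{1/2}\}}$ has $\ell^2$-norm $\prec a^{-1/4}$ and $\ell^1$-norm $\prec a^{-1}$. By Young's inequality,
\[
\|Y_1\|_{4/3\to4}\prec a^{-1/4},\qquad\|Y_1\|_{2\to2}\prec a^{-1}.
\]
Hence $\|Y_2\|_{2\to2}\prec a^{-1}$, while $\|Y_2\|_{1\to\infty}\prec a^{1/2}$. The Riesz--Thorin theorem gives $\|Y_2\|_{4/3\to4}\prec a^{-1/4}$.

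(ii) The first bound is \eqref{step}. So Lemma \ref{l.apriori} applies with $M=\Lambda^2$, and $Y:=\chi_xPG$ satisfies $\|Y\|_{\HS}^2\prec\Lambda^4/\eta'$. The resolvent identity reads
\[
\zeta\,\chi_x\Gamma=\chi_xPG'+i(\eta-\eta')\,YG'.
\]
Let $B$ be the union of the $Q_y$ with $|y-x|\leq a^{-3}$. We expand the Hilbert--Schmidt norm in an orthonormal basis and use Minkowski's inequality and (i):
\begin{align*}
\Bigl(\sum_{Q_y\subseteq B}\|YG'\chi_y\|_{\HS}^4\Bigr)^{\frac12}&\leq\|Y\|_{\HS}^2\,\|\1_BG'^*\|_{2\to4}^2\\
&=\frac{\|Y\|_{\HS}^2}{\eta'}\,\|\1_B\Im G'\1_B\|_{4/3\to4}\prec\frac{\Lambda^4a^{-1/4}}{\eta'^2}.
\end{align*}
With Lemma \ref{l.above} and \eqref{CT}, this gives $\sum_yg_{xy}^4\prec\Lambda^8a^{-1/2}$. The second bound now follows from Lemma \ref{l.apriori}, (iii).

(iii) In $\Sigma_x$ we replace $\tilde P_z$ and $T_z$ by $a\theta_z$, and $G$ by $m(\D)$. By \eqref{P.fluct}, Lemma \ref{l.apriori}, (ii), and part (ii) above,
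\[
\Bigl\|\Sigma_x-a^2\!\int_{Q_x}\theta_z\,m(\D)\,\theta_z\,\mu(dz)\Bigr\|\prec\Lambda^4a^{5/4}.
\]
By Lemma \ref{l.apriori}, (iv), \eqref{local.sum} and \eqref{S}, it follows that
\begin{equation}\label{selfcons}
\bigl(p-\zeta-a\,s[m]\bigr)\,m=1+O_\prec(\Lambda^5a^{1/4}).
\end{equation}
The function $s[m]$ is radial and $\Im s[m]\geq0$. By (ii) and \eqref{s.def}, $\|s[m]\|_{C^1}\prec\Lambda^2$. Choose $k_E$ with $p(k_E)=E$ and set $\zeta^*:=\zeta+a\,s[m](k_E)$. Then $\Im\zeta^*\geq\eta$ and $|\zeta^*-E|\prec a\Lambda^2=\Lambda^3\eta$. In particular $|p-E|\prec\Lambda^3|p-\zeta^*|$. Using \eqref{shell}, we obtain
\[
a\,\bigl|s[m](k)-s[m](k_E)\bigr|\prec a\Lambda^2|p(k)-E|\prec a\Lambda^5|p(k)-\zeta^*| .
\]
Inserting this into \eqref{selfcons} proves (iii).
\end{proof}

\subsection{The collision operator and concentration (Proof of Theorem \ref{t.main}, $(b)$)}
Fix $|\xi|\leq\Lambda$ and write $q:=a\xi$ and $\cL:=\cL_\xi$. For $E_1,E_2\in J$, let $\zeta_j:=E_j+i\eta$, let $G_j$ and $m_j$ be the corresponding resolvents and symbols, and set
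\begin{gather*}
w_j:=G_jf,\qquad\cN(E_j):=\bigl(a^{-1}+\E\|w_j\|^2\bigr)^{\frac12},\\
\nu:=\tau(\bar\zeta_1)-\tau(\zeta_2),\qquad\alpha:=\frac{\nu}{\bar\zeta_1-\zeta_2}.
\end{gather*}
The divided difference $\alpha$ is smooth in $(E_1,E_2)$, uniformly in $\eta$, and $|\nu|\gtrsim|E_1-E_2|+\eta$. By the spectral theorem, $\int_J\cN^2\,dE\lesssim\Lambda/a$.

\begin{lem}\label{l.collision}
For $b\in C^5$ supported in $\cA_0$, the quantity
\[
\mathcal R(b):=i\alpha\,\E\langle w_1,[P,A[b]]w_2\rangle-a\,\E\langle w_1,A[\cL b]w_2\rangle
\]
satisfies $|\mathcal R(b)|\prec\Lambda^5a^{5/4}\,\|b\|_{C^5}\,\cN(E_1)\cN(E_2)$.
\end{lem}

\begin{lem}\label{l.var}
For $t_0\leq t\leq1/\eta$ and every deterministic operator $A$ with $\|A\|\leq1$, the variance of $\langle U(t),AU(t)\rangle$ is $\prec\Lambda^{10}a^{1/2}$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{t.main}, $(b)$]
Assume $\|b\|_{C^5}=1$. Let $t_1:=T/a\leq1/\eta$ and $b_t:=e^{(T-at)\cL}b$ for $0\leq t\leq t_1$. By \eqref{dual}, $e^{T\cL}$ contracts the supremum norm and preserves the property of being supported in $\cA_0$. The radial derivative and the generators of rotations commute with $b\mapsto b^\circ$. So each derivative of order $j$ formed from them solves the same evolution equation, with a source bounded by $C\Lambda$ times the $C^{j-1}$-norm. By Duhamel's formula and induction on $j$,
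\begin{equation}\label{bt}
\|b_t\|_\infty\leq1,\qquad\|b_t\|_{C^5}\lesssim\Lambda^{10},\qquad\int_0^{t_1}\|\partial_tb_t\|_{C^5}\,dt\lesssim\Lambda^{12}.
\end{equation}

Let first $t\leq\min\{t_0,t_1\}$. Then $\|b_t-b_0\|_\infty\lesssim a\Lambda t$. In Fourier variables one sees that $|W(u(t);\xi,b_0)-W(f;\xi,b_0)|\lesssim t|q|$. So Lemma \ref{l.time} gives
\begin{equation}\label{early}
\E\bigl[|W(u_\eps(t);\xi,b_t)-W(f;\xi,b_0)|^2\bigr]^{\frac12}\prec a^{1/4}.
\end{equation}
This settles the case $t_1\leq t_0$.

For $t_0\leq t\leq t_1$, define
\[
Y(t):=\E\langle U(t),A[b_t]U(t)\rangle=\frac1{4\pi^2}\iint\bar\phi(E_1)\phi(E_2)\,e^{it\nu}\,\E\langle w_1,A[b_t]w_2\rangle\,dE_1dE_2 .
\]
By \eqref{early} and Lemmas \ref{l.time} and \ref{l.var}, it suffices to prove that $|Y(t_1)-Y(t_0)|\prec a^{1/20}$, since $a^{1/20}=\eps^{3/20}$. From $(P-\zeta_j)w_j=f$ we get, for every bounded $A$,
\[
i\nu\langle w_1,Aw_2\rangle=i\alpha\langle w_1,[P,A]w_2\rangle-i\alpha\bigl(\langle f,Aw_2\rangle-\langle w_1,Af\rangle\bigr).
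\]
As $\partial_tb_t=-a\cL b_t$, this yields
\[
Y'(t)=\frac1{4\pi^2}\iint\bar\phi(E_1)\phi(E_2)\,e^{it\nu}\Bigl(\mathcal R(b_t)-i\alpha\,\E\langle f,A[b_t]w_2\rangle+i\alpha\,\E\langle w_1,A[b_t]f\rangle\Bigr)dE_1dE_2 .
\]
Note that $|e^{it\nu}|\lesssim1$. The factor $\E\langle f,A[b_t]w_2\rangle$ does not depend on $E_1$, and $\tau'$ does not vanish. Repeated integration by parts in $E_1$ thus bounds the second term by $C_Nt^{-N}\eta^{-1}$ for every $N$. This is negligible because $t\geq t_0$. The third term is treated in the same way, using $E_2$.

For the first term we integrate in time first and use that $\mathcal R$ is linear. One integration by parts and \eqref{bt} give
\[
\Bigl\|\int_{t_0}^{t_1}e^{it\nu}b_t\,dt\Bigr\|_{C^5}\lesssim\frac{\Lambda^{12}}{|\nu|}.
\]
By Lemma \ref{l.collision} and Schur's test,
\[
|Y(t_1)-Y(t_0)|\prec\Lambda^{17}a^{5/4}\iint_{J\times J}\frac{\cN(E_1)\cN(E_2)}{|E_1-E_2|+\eta}\,dE_1dE_2\prec\Lambda^{18}a^{1/4}=a^{1/20}.\qedhere
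\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.collision}]
Assume $\|b\|_{C^5}=1$ and write $A=A[b]$ and $\cN_j=\cN(E_j)$. The kernels of $A$ and $b(\D)$ are $O((1+|x-y|)^{-5})$. By Lemma \ref{l.below}, (ii), and \eqref{sum.rule}, for $B\in\{I,A,A^*,b(\D)\}$ we have
\begin{equation}\label{sandwich}
\|\Pi_xBG_j\Pi_x\|\prec\Lambda^2,\qquad\|\Pi_xB(G_j-m_j(\D))\Pi_x\|\prec\Lambda^4a^{1/4}.
\end{equation}
The same holds for $G_j^*$ in place of $G_j$, and with $B$ on the other side. Set
\[
\omega_{j,x}:=\|\Pi_xw_j\|+\|\Pi_xAw_j\|+\|\Pi_xA^*w_j\| .
\]
Then $\sum_x\omega_{j,x}^2\lesssim R^3\|w_j\|^2$. By \eqref{CT}, the $\omega_{j,x}$ have a deterministic majorant with $\ell^2$-norm at most $a^{-C}$.

\emph{Step 1: integration by parts.} We write $V=\sum_x\chi_xV$ and apply \eqref{cov} to each summand. The sum converges absolutely, thanks to the majorants and \eqref{CT}. Since $\partial_zw_j=-G_jT_{z,j}w_j$, we obtain
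\[
\E\langle w_1,[V,A]w_2\rangle=\int\E\langle w_1,\mathcal K_zw_2\rangle\,\mu(dz),
\]
where
\[
\mathcal K_z:=-T_{z,1}^*G_1^*[\tilde P_z,A]-[\tilde P_z,A]G_2T_{z,2}+T_{z,1}^*G_1^*[\tilde P_z,A]G_2T_{z,2}.
\]
For $z\in Q_x$, every resolvent in $\mathcal K_z$ occurs in one of the forms \eqref{sandwich}. So the last term, integrated over $Q_x$, contributes $O_\prec(\Lambda^4a^2\omega_{1,x}\omega_{2,x})$. In the other two terms we replace $T_{z,j}$ and $\tilde P_z$ by $a\theta_z$, and the resolvents by their means. By \eqref{P.fluct}, Lemma \ref{l.apriori}, (ii), and \eqref{sandwich}, the error over $Q_x$ is $O_\prec(\Lambda^4a^{5/4}\omega_{1,x}\omega_{2,x})$. We sum over $x$ with \eqref{sum.rule}. Up to a total error $O_\prec(\Lambda^4a^{5/4}\cN_1\cN_2)$, the operator $\mathcal K_z$ is thus replaced by
\[
a^2\bigl(-\theta_z\bar m_1(\D)\theta_zA+\theta_z\bar m_1(\D)A\theta_z-\theta_zAm_2(\D)\theta_z+A\theta_zm_2(\D)\theta_z\bigr).
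\]

We now move the factor $e^{iq\cdot x}$ of $A$ to the far left. It is constant up to $O(R|q|)$ on the support of $\theta_z$. In the second term we first commute it with $b(\D)$; the commutator has kernel $O(|q|(1+|x-y|)^{-4})$. By Lemma \ref{l.below}, (ii), the total cost is $O_\prec(a|q|\Lambda^2\cN_1\cN_2)$. With \eqref{S} we arrive at
\begin{equation}\label{VA}
\E\langle w_1,[V,A]w_2\rangle=a\,\E\langle w_1,A[c]w_2\rangle+O_\prec(\Lambda^4a^{5/4}\cN_1\cN_2),
\end{equation}
where $c:=s[(\bar m_1-m_2)b]-b\,s[\bar m_1-m_2]$.

\emph{Step 2: computation of $c$.} Fix $k$ and let $d(k):=|p(k)-E_1|+|p(k)-E_2|$. By \eqref{s.def},
\[
c(k)=\int(\bar m_1-m_2)\,F\,dk',\qquad F(k'):=\frac\lambda{(2\pi)^3}\,\E_\rho\bigl[|\Theta_\rho(k',k)|^2\bigr]\,\bigl(b(k')-b(k)\bigr).
\]
We have $\|F\|_{L^1}+\|F\|_{C^1}\prec1$, uniformly in $k$. Let $I(\zeta):=\int F/(p-\zeta)\,dk'$. By \eqref{shell}, $\int|F|/|p-\zeta_j^*|\,dk'\prec1$. So Lemma \ref{l.below}, (iii), gives $|c(k)|\prec1$ and
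\[
c(k)=I(\overline{\zeta_1^*})-I(\zeta_2^*)+O_\prec(\Lambda^5a^{1/4}).
\]
Suppose that $d(k)\leq c_0$, so that $k\in\cA$. In the variable $p(k')$, the part of $I$ coming from $\cA$ is the Cauchy integral of a $C^1$ density. The remaining part is analytic near $J$. By the Plemelj--Privalov theorem, $I$ is $\frac12$-H\"older continuous up to the real axis from either side, in the $\frac32c_0$-neighbourhood of $J$, with norm $\prec1$. Its jump at $p(k)$ is
\[
I(p(k)-i0)-I(p(k)+i0)=-\frac{2\pi i}{p'(|k|)}\int_{|k'|=|k|}F\,dS .
\]
By \eqref{P.mean}, up to errors $O_\prec(a^{1/2})$, the surface integral equals $8\lambda\E_\rho[\rho^2]\,|k|^2p_0^2\,(b^\circ-b)$, and $p'=|\nabla p_0|=2|k||p_0|$. Therefore
\begin{equation}\label{c}
i\,c(k)=\sigma|\nabla p_0(k)|\,(b^\circ-b)(k)+O_\prec\bigl(\Lambda^5a^{1/4}+d(k)^{1/2}\bigr).
\end{equation}

\emph{Step 3: restriction to the energy shell.} We have $[p(\D),A]=A[(p(\cdot+q)-p)b]$. So \eqref{VA} gives
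\[
\mathcal R(b)=a\,\E\langle w_1,A[n]w_2\rangle+O_\prec(\Lambda^4a^{5/4}\cN_1\cN_2),
\]
where
\[
n:=i\alpha\Bigl(\frac{p(\cdot+q)-p}{a}\,b+c\Bigr)-\cL b .
\]
Always $|n|\prec\Lambda$. If $d(k)\leq c_0$, then $\alpha=\tau'(p_0(k))+O_\prec(a+d(k))$. Moreover $\tau'(p_0)\nabla p_0=v$. By \eqref{P.mean} and \eqref{c}, the leading terms of $n$ cancel, and for all $k$
\[
|n(k)|\prec\Lambda^5\bigl(a^{1/4}+d(k)^{1/2}\bigr)\lesssim\Lambda^5\bigl(a^{1/4}+a^{-1/4}d(k)\bigr).
\]
We may thus write $n=n_0+n_1(p-E_1)+n_2(p-E_2)$, with $\|n_0\|_\infty\prec\Lambda^5a^{1/4}$ and $\|n_1\|_\infty+\|n_2\|_\infty\prec\Lambda^5a^{-1/4}$.

We have $(p(\D)-E_j)w_j=f-Vw_j+i\eta w_j$. By \eqref{P.fluct} and \eqref{sum.rule}, $\E\|Vw_j\|^2\prec a\,\E\|w_j\|^2$. Hence
\[
\E\|(p(\D)-E_j)w_j\|^2\prec a\,\cN_j^2 .
\]
Since also $\|[p(\D),e^{iq\cdot x}]\|\lesssim|q|\leq a^{1/2}$, Cauchy--Schwarz gives $|\E\langle w_1,A[n]w_2\rangle|\prec\Lambda^5a^{1/4}\cN_1\cN_2$. This proves the lemma.
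\end{proof}

\begin{proof}[Proof of Lemma \ref{l.var}]
Write $U=U(t)$; by Lemma \ref{l.time}, $\|U\|\lesssim1$. For $w\in L^2(\R^3)$, let
\[
\Xi_x(w)^2:=\int_{\supp\phi}\bigl(\|\Pi_xGw\|^2+\|\Pi_xG^*w\|^2\bigr)\,dE\leq\frac{2\pi}\eta\|w\|^2 .
\]
Let $z\in Q_x$. By \eqref{U} and the sure bound in Lemma \ref{l.apriori}, (ii),
\[
|\langle w,\partial_zU\rangle|\lesssim a\Lambda R^4\,\Xi_x(w)\,\Xi_x(f)\qquad\text{for all }w .
\]
In particular $\|\partial_zU\|^2\lesssim a\Lambda^3R^8\,\Xi_x(f)^2$, and so
\[
|\partial_z\langle U,AU\rangle|\lesssim a\Lambda^3R^8\,\Xi_x(f)\bigl(\Xi_x(f)+\Xi_x(AU)+\Xi_x(A^*U)\bigr).
\]
By Lemma \ref{l.poisson}, it suffices to show that, for every random $w$ with $\|w\|\leq1$,
\begin{equation}\label{smooth}
\E\sum_x\Xi_x(f)^2\,\Xi_x(w)^2\prec\Lambda^4a^{-1/2}.
\end{equation}

We partition $\R^3$ into cubes $B$ of side $\lceil a^{-3}\rceil$ and claim that
\[
\kappa_B:=\sup_{\|w\|\leq1}\Bigl(\sum_{Q_x\subseteq B}\Xi_x(w)^4\Bigr)^{\frac12}\prec\Lambda^2a^{-1/4}.
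\]
Given the claim, we split $f=\1_{3B}f+\1_{(3B)^c}f$ in the terms with $Q_x\subseteq B$. By \eqref{CT}, the second parts contribute $O(a^N)$ in total. The first parts contribute at most $C\sum_B\E[\kappa_B^2]\,\|\1_{3B}f\|^2$, which gives \eqref{smooth}.

The claim is a local form of Kato's smoothing estimate. By duality, it suffices to bound
\[
\int_{\supp\phi}\bigl(\|\psi Gw\|^2+\|\psi G^*w\|^2\bigr)\,dE
\]
uniformly over $\psi=\sum_{Q_x\subseteq3B}\psi_x\chi_x$ with $\psi_x\geq0$ and $\sum\psi_x^4\leq1$. The component $\1_{J^c}(P)w$ contributes $O(1)$, so we may assume that $w=\1_J(P)w$. As functions of $E$, the vectors $Gw$ and $G^*w$ are Fourier transforms of functions supported on opposite half-lines. By Plancherel's theorem, the integral is at most
\[
4\int_\R\|\psi\Im G\,w\|^2\,dE\leq4\pi\sup_{E\in\R}\|\psi\,\1_J(P)\Im G\,\psi\| ,
\]
where we used $\int\langle w,\Im G\,w\rangle\,dE=\pi\|w\|^2$. Let $E'$ be the point nearest to $E$ in a fixed $\eta'$-net of $J$. By the spectral theorem,
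\[
0\leq\1_J(P)\Im G\lesssim\Lambda^2\Im(P-E'-i\eta')^{-1}.
\]
H\"older's inequality, Lemma \ref{l.below}, (i), and a union bound over the net prove the claim.
\end{proof}

\subsection{Proof of Corollary \ref{c.main}}
The evolutions are contractions, so by density we may assume that $\hat f\in C_c^\infty(\R^3\setminus\{0\})$. For bounded $\xi$,
\[
W(f;\xi,e^{T\cL_\xi}b)=\mathbf E\bigl[e^{i\xi\cdot X_T}b(K_T)\bigr]+O(a\|b\|_\infty),
\]
uniformly in $T$. Theorem \ref{t.main}, $(b)$, with a large enough annulus, gives the first limit in (a).

Now take $b$ radial, with $0\leq b\leq1$ and $b=1$ on $\supp\hat f$. The theorem with $\xi=0$ gives, uniformly for $T\leq\Lambda$,
\[
\E\|(1-b(\D))u_\eps(T/a)\|^2\leq1-\E\,W(u_\eps(T/a);0,b)\to0 .
\]
Hence $\int e^{i\xi\cdot X}d\pi_\eps^T-\mathbf E[e^{i\xi\cdot X_T}]\to0$ in $L^2(\P)$, uniformly for bounded $\xi$ and $T\leq\Lambda$. By Fourier inversion, the same holds for Schwartz test functions. Since $\pi_\eps^T$ has mass at most $1$, this proves (a).

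For (b) we replace $\xi$ by $\xi/\sqrt{T_\eps}$. Given $K_0$, the free flights after the first one are i.i.d.\ and isotropic, with exponential length of mean $1/\sigma$. Their number up to time $T$ is asymptotic to $\sigma|v(K_0)|T$. By the central limit theorem, $X_T/\sqrt T$ converges in law to a centred Gaussian vector with covariance $\frac{2|v(K_0)|}{3\sigma}\,\mathrm{Id}$. \qed

\section{Auxiliary results}\label{s.aux}

For $s\in[0,1]$, keep each hole independently with probability $s$ and add an independent Poisson process of intensity $(1-s)\mu$. The new configuration $\omega_s$ has the same law as the original configuration $\omega$. Let
\[
\mathcal TF:=\int_0^1\E[F(\omega_s)\,|\,\omega]\,ds .
\]
By Jensen's inequality, $\mathcal T$ is a contraction on $L^r(\P;\mathcal H)$ for every $r\geq1$ and every separable Hilbert space $\mathcal H$. We use the covariance identity \cite[Theorem 20.2]{LP}: if $F,F'\in L^2(\P;\mathcal H)$ and $\partial F,\partial F'\in L^2(\P\otimes\mu;\mathcal H)$, then
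\begin{equation}\label{cov}
\E\langle F-\E[F],F'\rangle=\int\E\langle\mathcal T\partial_zF,\partial_zF'\rangle\,\mu(dz).
\end{equation}
It is stated there for scalar functionals, and it extends to $\mathcal H$ by expansion in a basis.

\begin{lem}\label{l.poisson}
Let $F$ be a bounded $\mathcal H$-valued functional. Assume that $\|\partial_zF\|\leq aY_x$ for all $z\in Q_x$, with random variables $Y_x$, and let $Y:=(\sum_xY_x^2)^{1/2}$. Then, for every $r\geq2$,
\[
\E\bigl[\|F-\E[F]\|^r\bigr]^{\frac1r}\leq C_r\,a^{1/2}\,\E[Y^r]^{\frac1r}.
\]
\end{lem}

Let $X$ be a Brownian motion in $\R^3$ with generator $\Delta$, and let $S(r,t)$ be the closed $r$-neighbourhood of $X[0,t]$. We use Spitzer's formula \cite{Spitzer} and Le Gall's variance bound \cite{LG}:
\begin{equation}\label{spitzer}
\begin{gathered}
\mathbf E|S(r,t)|=4\pi rt+8\sqrt\pi\,r^2\sqrt t+\tfrac43\pi r^3,\\
\operatorname{Var}|S(1,t)|\lesssim t\log t\quad\text{for }t\geq2 .
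\end{gathered}
\end{equation}

\begin{lem}\label{l.sausage}
Let $\rho\in(0,1]$ and $S_\rho:=S(a\rho,1)$. Then $\mathbf E\bigl|a^{-1}|S_\rho|-4\pi\rho\bigr|\lesssim aR^{1/2}$. If $\|\varphi\|_{C^1}\leq1$, then
\[
\mathbf E\Bigl|a^{-1}\!\int_{S_\rho}\varphi\,dx-4\pi\rho\int_0^1\varphi(X_s)\,ds\Bigr|\lesssim a^{1/2}.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{l.poisson}]
We may assume that $\E[Y^r]<\infty$. Let $Z:=F-\E[F]$ and apply \eqref{cov} with $F'=\|Z\|^{r-2}Z$, for which
\[
\|\partial_zF'\|\leq C_r\|\partial_zF\|\bigl(\|Z\|^{r-2}+\|\partial_zF\|^{r-2}\bigr).
\]
H\"older's inequality and the contraction property of $\mathcal T$ give
\[
\E\|Z\|^r\leq C_r\,\E\bigl[\|Z\|^r\bigr]^{1-\frac2r}\,\E\Bigl[\Bigl(\int\|\partial_zF\|^2\mu(dz)\Bigr)^{\frac r2}\Bigr]^{\frac2r}+C_r\,\E\int\|\partial_zF\|^r\mu(dz).
\]
The first integral is at most $\lambda aY^2$. The second is at most $\lambda a^{r-1}Y^r\leq\lambda a^{r/2}Y^r$. We conclude by Young's inequality.
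\end{proof}

\begin{proof}[Proof of Lemma \ref{l.sausage}]
The first bound follows from \eqref{spitzer} and Brownian scaling.

For the second, split $[0,1]$ into $N=\lceil1/a\rceil$ equal intervals, with left endpoints $t_j$ and sausages $S^j$ of radius $a\rho$. By \eqref{spitzer},
\[
\mathbf E|S^j|=4\pi a\rho/N+O(a^{5/2}).
\]
Write $|S^j|^2$ as a double integral over pairs of points. The strong Markov property, at the first time one of the two points is covered, gives $\mathbf E|S^j|^2\leq2(\mathbf E|S^j|)^2\lesssim a^4$. We now make four replacements, each with an error $O(a^{3/2})$ in $L^1$.

First, we replace $\int_{S_\rho}\varphi$ by $\sum_j\int_{S^j}\varphi$. The function $\sum_j\1_{S^j}-\1_{S_\rho}$ is nonnegative, and the mean of its integral is $O(a^{3/2})$ by \eqref{spitzer}. Second, we replace $\int_{S^j}\varphi$ by $\varphi(X_{t_j})|S^j|$, using Cauchy--Schwarz and $\mathbf E[(\diam S^j)^2]\lesssim a$. Third, we replace $|S^j|$ by its mean. The error is a martingale with $L^2$-norm $\lesssim N^{1/2}a^2$. Finally, we replace the Riemann sum $\sum_j\varphi(X_{t_j})\,\mathbf E|S^j|$ by $4\pi a\rho\int_0^1\varphi(X_s)\,ds$.
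\end{proof}

\end{document}
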